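\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{Saari's conjecture for any number of bodies with hierarchical masses in the planar Newtonian problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Saari's conjecture says that a solution of the Newtonian $N$-body problem with constant moment of inertia must be a relative equilibrium. In the plane it has been proved for three bodies and for four equal masses.

We prove it in the plane for every $N$ on a non-empty open set of masses. Two masses are free, apart from finitely many ratios, and the others decrease sufficiently fast. Nothing is assumed about the motion.
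\end{abstract}

\section{Saari's conjecture and plan of this paper}

Let $N$ point masses $m_k>0$ move in the plane with Lagrangian $K+U$, where
\[
K=\frac12\sum_k m_k|\dot q_k|^2,\qquad U=\sum_{j<k}\frac{m_jm_k}{r_{jk}},\qquad r_{jk}=|q_j-q_k|.
\]
With the centre of mass at the origin, the moment of inertia is $I=\sum m_k|q_k|^2$. A \emph{relative equilibrium} is a motion in which the configuration turns rigidly at a constant rate. Such a motion has constant $I$, and Saari \cite{Saari} proposed the converse.

\begin{conjecture}[Saari's conjecture]
A motion with constant $I$ is a relative equilibrium.
\end{conjecture}

The Lagrange--Jacobi identity $\ddot I=4(K-U)+2U$ and conservation of energy show that a motion with constant $I$ has constant $U$, and that $2K=U$. Our result is the following.

\begin{theorem}\label{main}
For each $N\ge3$ there is a finite set $F_N\subset(0,\infty)$ with the following property. Given $m_1,m_2>0$ with $m_2/m_1\notin F_N$, there is $\kappa>1$ such that Saari's conjecture holds in the planar $N$-body problem whenever
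\begin{equation}\label{region}
0<m_3<1/\kappa,\qquad 0<m_{k+1}<m_k^{\kappa}\quad(3\le k<N).
\end{equation}
The set of masses for which the conjecture holds has non-empty interior in $(0,\infty)^N$.
\end{theorem}

To our knowledge, the conjecture was not known for any choice of five or more positive masses. The theorem covers all planar motions, including those with close encounters or with subsystems of very different sizes. It does not settle the conjecture for arbitrary masses or in space.

Section~2 reviews earlier work. Section~3 introduces complex variables and a stronger form of the conjecture, which we show to survive the addition of a light body. In Section~4 we suppose that it does not survive and derive a necessary condition. Section~5 shows that this condition cannot be met and completes the induction. Section~6 contains a summary and some comments.

\section{Earlier work on the conjecture}

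Table~1 lists the main results for the Newtonian force.

\begin{table}[h]
\centering
\caption{Cases in which Saari's conjecture is proved.}
\medskip
\begin{tabular}{l|l|l|l}
\hline\hline
bodies & masses & motion & reference\\
\hline
$3$ & equal & planar & \cite{McCord}\\
$3$ & all & any dimension & \cite{Moeckel1,Moeckel2}\\
$4$ & equal & planar & \cite{MitraCao}\\
any $N$ & all & collinear & \cite{DPS}\\
restricted problem & rigidly rotating primaries & planar & \cite{RM,Zhou}\\
any $N$ & an open set & planar & this paper\\
\hline\hline
\end{tabular}
\end{table}

\subsection{Three and four bodies}
McCord \cite{McCord} treated three equal masses in the plane. Moeckel treated three arbitrary masses, first in the plane \cite{Moeckel1} and then in every dimension \cite{Moeckel2}. Mitra and Cao \cite{MitraCao} recently proved the planar case of four equal masses, using the complex algebraic closure of the orbit and computer certificates.

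\subsection{Any number of bodies}
For general $N$, the known results restrict the motion or change the force. Diacu, P\'erez-Chavela and Santoprete \cite{DPS} settled collinear motions, and Yu and Zhang \cite{YZ} settled motions of elliptic type. Schmah and Stoica \cite{SS} proved an analogue for generic vector fields. Roberts \cite{Roberts} found five-body counterexamples with one negative mass. The preprint \cite{claim} announces a general proof. We do not use it, and the later work \cite{MitraCao} treats even four bodies as a new case.

The closest result to ours is that of Zhou \cite{Zhou}, which extends work of Roberts and Melanson \cite{RM}. It says that a massless particle moving with constant amended potential among uniformly rotating centres is at rest in the rotating frame. This does not pass directly to a small positive mass. Small oscillations of the heavy bodies, and tides from distant bodies, can be as large as the whole contribution of the light body. Lemma~\ref{restricted} strengthens Zhou's statement enough to absorb these effects.

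\subsection{Origin of the method}
The main idea comes from Fujiwara, Fukuda, Ozaki and Taniguchi \cite{FFOT}, who proved Saari's homographic conjecture for three bodies in the plane. They turn the constraint into an analytic necessary condition, continue it to an unphysical complex point, and find a term there that nothing can cancel. We use this idea twice: at the complex collisions of the light body, and across the complex collisions between distant clusters.

The coordinates $z,w$ below are used as in Albouy and Kaloshin \cite{AK}. Adding small masses one at a time is Xia's method for central configurations \cite{Xia}, and Lemma~\ref{regular} is a version of his argument. The use of Noetherianity in Lemma~\ref{noether} is familiar from the study of Bautin ideals, as in \cite{FY}.

\section{Dynamical variables and equations of motion}

\subsection{Notations}
For $q_k=(x_k,y_k)$ put $z_k=x_k+iy_k$ and $w_k=x_k-iy_k$, and write $z_{jk}=z_j-z_k$, $w_{jk}=w_j-w_k$. We treat $z$, $w$ and $t$ as independent complex variables. Newton's equations become
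\begin{equation}\label{newton}
\ddot z_k=\sum_{j\neq k}\frac{m_jz_{jk}}{r_{jk}^3},\qquad
\ddot w_k=\sum_{j\neq k}\frac{m_jw_{jk}}{r_{jk}^3},\qquad
r_{jk}^2=z_{jk}w_{jk}\ne0 .
\end{equation}
A \emph{state} of a set of bodies is the collection of its $z_{jk},w_{jk},\dot z_{jk},\dot w_{jk},r_{jk}$. It determines a germ of a holomorphic solution. It is \emph{physical} if it comes from real positions and velocities and all $r_{jk}>0$. The \emph{complex rotations} $(z,w)\mapsto(z/\zeta,\zeta w)$ preserve the equations. We put $\|\zeta\|=\max(|\zeta|,|\zeta|^{-1})$.

For a set $C$ of bodies, $(z_C,w_C)$ is its centre of mass. Its internal moment of inertia, kinetic energy and potential are $I_C,K_C,U_C$, and $E_C=K_C-U_C$. If its interactions with the other bodies have potential $U'$, then
\begin{equation}\label{LJ}
\begin{aligned}
\ddot I_C&=4E_C+2U_C+2\sum_{k\in C}\bigl[(z_k-z_C)\partial_{z_k}+(w_k-w_C)\partial_{w_k}\bigr]U',\\
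\dot E_C&=\sum_{k\in C}\bigl[(\dot z_k-\dot z_C)\partial_{z_k}+(\dot w_k-\dot w_C)\partial_{w_k}\bigr]U'.
\end{aligned}
\end{equation}

An \emph{exponential polynomial} is a finite sum of terms $ct^ke^{\mu t}$ with $c,\mu\in\C$.

\begin{lemma}\label{noether}
Let $F$ be a polynomial vector field on $\C^d$ and $G$ a polynomial. Let $y_n(t)$ be solutions with $y_n(0)\to y^*$, where $F(y^*)=0$. If $g_n=(G(y_n(t))-G(y_n(0)))/\eta_n$ converges uniformly near $t=0$ for some numbers $\eta_n$, then its limit is an exponential polynomial.
\end{lemma}

\begin{proof}
The ideals generated by the Lie derivatives $FG,\dots,F^kG$ stabilise. So $F^{k+1}G=\sum_{l=1}^kh_lF^lG$ for some $k$ and some polynomials $h_l$. Thus $g_n^{(k+1)}=\sum h_l(y_n(t))g_n^{(l)}$, and the limit solves a linear equation with the constant coefficients $h_l(y^*)$.
\end{proof}

The same stabilisation shows that constancy of $U$, or of $I$, along a solution is expressed by finitely many polynomial equations in the state, the $1/r_{jk}$ and the masses.

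We use three standard facts about semialgebraic sets \cite{BCR}. Sets defined from them by first-order formulas are semialgebraic. A semialgebraic family of non-empty sets has a semialgebraic choice function. A semialgebraic function of $\eps>0$ either vanishes for all small $\eps$ or is asymptotic to $c\eps^a$ with $c\neq0$.

\subsection{Split systems and steady states}
A \emph{central configuration} is a tuple of distinct points $a_k\in\C$ with
\begin{equation}\label{cc}
a_k=\sum_{j\ne k}m_j\frac{a_k-a_j}{|a_k-a_j|^3}.
\end{equation}
Its centre of mass is $0$. It is \emph{nondegenerate} if the kernel of the linearised equation consists of the infinitesimal rotations. A state is \emph{steady} if, for some central configuration,
\[
z_{jk}=\alpha(a_j-a_k),\quad w_{jk}=\beta(\bar a_j-\bar a_k),\quad r_{jk}=\rho|a_j-a_k|,\quad \dot z_{jk}=i\omega z_{jk},\quad \dot w_{jk}=-i\omega w_{jk},
\]
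with complex numbers satisfying $\alpha\beta=\rho^2$ and $\omega^2\rho^3=1$. A physical steady state is a relative equilibrium, and its angular velocity $\omega$ is real and non-zero. A single body counts as steady.

A \emph{splitting} is a partition of the bodies into \emph{blocks}. In the corresponding split system, bodies interact only within their block. The quantities $U$, $I$ and $K$ then denote the sums of $U_B$, $I_B$ and $K_B$ over the blocks.

\begin{definition}
The masses are \emph{good} if the following holds for every splitting. If a physical state $p$ has constant $U$ and constant $I$, then every complex state with constant $U$ that is close enough to $p$ has all its blocks steady.
\end{definition}

This is a semialgebraic condition on the masses. Applied to $p$ itself, with one block, it gives Saari's conjecture. Any two masses are good, because constant $U$ then means constant $r_{12}$, which makes the state steady.

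\subsection{The restricted problem}
Let at least two \emph{primaries} form a physical steady state with angular velocity $\omega$. In the rotating frame, centred at their centre of mass, they sit at points $a_j$. The \emph{amended potential} of a massless body at $(z,w)$ is
\[
\Phi=\frac{\omega^2}{2}zw+\sum_j\frac{m_j}{r_j},\qquad r_j^2=(z-a_j)(w-\bar a_j).
\]
A real scaling, with a time reversal if necessary, makes $\omega=1$. Then the $a_j$ satisfy \eqref{cc}, and the massless body obeys
\begin{equation}\label{rest}
\ddot z+2i\dot z=2\Phi_w,\qquad \ddot w-2i\dot w=2\Phi_z,\qquad \dot z\dot w-2\Phi=\text{const}.
\end{equation}
We call it \emph{steady} if $z$ and $w$ are constant. If there is only one primary, the massless body solves Kepler's problem, and we call it steady if its distance $r$ is constant. To treat both cases together, put
\[
\Psi=\Phi\quad\text{(two or more primaries)},\qquad \Psi=r^2\quad\text{(one primary)}.
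\]

Define finite subsets of $[0,\infty]$ by $\mathcal B_0=\{0,\infty\}$ and
$\mathcal B_{k+1}=\mathcal B_k\cup\{(3b+1)^{\pm1}:b\in\mathcal B_k\}$.

\begin{definition}
The masses are \emph{$k$-regular} if every subset of at least two bodies has the following properties.
\begin{enumerate}
\item It has finitely many central configurations up to rotation, all nondegenerate.
\item In each of them, the centre of mass is neither a body nor a critical point of $\Phi$.
\item At each real critical point of $\Phi$, the ratio of the two Hessian eigenvalues is not in $\mathcal B_k$.
\end{enumerate}
\end{definition}

The Hessian has positive trace, so the ratio is defined. For $k=0$, property 3 says that the real critical points are nondegenerate. Most of the paper proves the following statement.

\begin{proposition}\label{inherit}
If $(m_1,\dots,m_N)$ is good and $0$-regular, then $(m_1,\dots,m_N,\eps)$ is good for all sufficiently small $\eps>0$.
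\end{proposition}

\section{Necessary condition for a non-steady motion}

In this section, and up to Section~5.3, we assume that Proposition~\ref{inherit} fails. The first $N$ bodies are the \emph{primaries}, and the last is the \emph{light body}. All asymptotic notation refers to $\eps\to0$.

\subsection{A family of counterexamples and its clusters}
By semialgebraicity, each splitting either violates the definition of good masses for all small $\eps$ or satisfies it for all small $\eps$. Take a violating splitting with the fewest blocks of size at least two.

Let $p$ be a physical state at which the violation occurs. It is a limit of states with constant $U$ in which some block is not steady. Suppose that a block $B$ with $|B|\ge2$ were steady in infinitely many of these states. Then $U_B$ and $I_B$ would be constant along the motion of $p$. Dissolving $B$ into single bodies would give a violating splitting with fewer such blocks, which is impossible.

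We can therefore choose, semialgebraically in $\eps$, two states $p(\eps)$ and $x(\eps)$ as follows. The state $p$ is physical, has constant $U$ and $I$, and is scaled so that
\begin{equation}\label{scale}
\max\{r_{jk}^{-3/2},\ |\dot z_{jk}|/r_{jk}\}=1,
\end{equation}
where the maximum runs over all pairs within blocks. The state $x$ has constant $U$, satisfies $|x-p|\le\eps$, and has \emph{no steady block of size at least two}.

Call a pair in one block \emph{near} if its distance at $p$ stays bounded, and \emph{far} otherwise. The near pairs divide the blocks into \emph{clusters}. A cluster is \emph{proper} if it has at least two bodies. For distinct clusters $C,C'$ of one block, put $Z=z_C-z_{C'}$ and $W=w_C-w_{C'}$, and let $R=R_{CC'}$ be the value of $|Z|$ at $p$. We also write $R_{jk}=R_{CC'}$ for $j\in C$, $k\in C'$.

By \eqref{scale}, $2K=U=O(1)$ at $p$. So the primaries of a block have bounded relative velocities. So does the light body if it lies in a proper cluster. Hence there are $a,b>0$ such that $\eps^{-a}\le R\le\eps^{-b}$ for all the $R$, and one of two cases occurs at $x(\eps)$:
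\begin{itemize}
\item $|\dot Z|+|\dot W|\le\eps^aR$ for all pairs of clusters;
\item the light body is a cluster by itself and $|\dot Z|\asymp R$ for some pair of clusters. We call this the \emph{ballistic case}.
\end{itemize}

In each proper cluster fix a reference pair $(j,k)$, made of primaries if possible. For any state put $\zeta_C=z_{jk}/r_{jk}$, and let $\hat x_C$ be the state of $C$ after the complex rotation by $\zeta_C$. For a single body put $\zeta_C=1$.

To take limits of solutions we freeze $\zeta_C$ at the initial time and use the \emph{normalised variables}
\[
(z_{jk}/\zeta_C,\ \zeta_Cw_{jk},\ r_{jk})\quad\text{for near pairs},\qquad
(z_{jk},w_{jk},r_{jk})/R_{jk}\quad\text{for far pairs}.
\]
In the equations for a pair $(j,k)$ with $j\in C$, the force from a pair $(j,l)$ has the following coefficient, and likewise for $(k,l)$:
\begin{equation}\label{coef}
\begin{array}{c|cc}
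 &(j,l)\text{ near}&(j,l)\text{ far}\\ \hline
(j,k)\text{ near}& m_l& m_l\zeta_C^{\pm1}/R_{jl}^2\\
(j,k)\text{ far}& m_l\zeta_C^{\pm1}/R_{jk}& m_l/(R_{jk}R_{jl}^2)
\end{array}
\end{equation}
Suppose that $\|\zeta_C\|=O(R_{CC'})$ for all $C,C'$, and that the normalised initial data converge with non-zero distances. Then these coefficients are bounded, and those in the last column tend to zero. Along a subsequence, the normalised solutions converge on a fixed disc about $t=0$. In the limit the primaries of each cluster form an isolated system, and the light body, if it is in a proper cluster, solves the corresponding restricted problem. Moreover $U$ tends to the sum of the potentials of the primaries within the clusters.

\begin{lemma}\label{base}
As $\eps\to0$, the primaries of each cluster of $p(\eps)$ tend to a physical steady state.
\end{lemma}

\begin{proof}
The limit is a physical state of the primaries, split according to the clusters. It has constant $U$, so its distances are bounded below and it exists for all real $t$. Its $\ddot I=4(K-U)+2U$ is constant. Since $2K=U$ at $p(\eps)$, and the limit can only lose kinetic energy, this constant is at most $0$. A non-negative concave function on the real line is constant, so $I$ is constant. Now use the goodness of the primaries.
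\end{proof}

\subsection{Admissible sequences}
We shall take limits at $x(\eps)$ and also at later complex times. The next definition covers both. In it $\delta>0$ is a small fixed number. We pass to subsequences freely, so that all the ratios considered have limits in $[0,\infty]$.

\begin{definition}
A sequence of states with constant $U$, with $\eps=\eps_n\to0$, is \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(A1)] Each $\hat x_C$ converges to a state whose primaries are in the steady state of Lemma~\ref{base}, up to a real rotation. If the light body is in a proper cluster and is steady in the limit, the limit state of that cluster is physical.
\item[(A2)] For distinct clusters of a block, $Z/R\to\alpha$ and $W/R\to\bar\alpha$ with $|\alpha|=1$. Also $\|\zeta_C\|\le\delta R$, and $r_{jk}/R=1+O(\delta)$ for the far pairs.
\item[(A3)] Either the states are the $x(\eps_n)$ and we are in the ballistic case, or all of the following hold for some sign $\sigma$.
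\begin{itemize}
\item $\dot Z,\dot W=o(R)$ for all pairs of clusters.
\item If $\|\zeta_C\|\asymp R_{CC'}$, then $\log|\zeta_C|$ has the sign of $-\sigma\omega_C$.
\item If $\|\zeta_C\|\asymp\|\zeta_{C'}\|\asymp R_{CC'}$, then $|\omega_C|=|\omega_{C'}|$.
\end{itemize}
\end{itemize}
\end{definition}

Here $\omega_C$ is the limiting angular velocity. It is defined when $C$ has two or more primaries, or consists of one primary and a light body that is steady in the limit. The last two conditions of (A3) concern only such clusters.

The light body is \emph{active} if it lies in a proper cluster and is not steady in the limit. A far pair $j\in C$, $k\in C'$ is \emph{quiet} if $\dot Z,\dot W=o(R)$ and
\[
m_l\|\zeta_C\|=o(R)\ \text{ for }l\in C\setminus\{j\},\qquad m_l\|\zeta_{C'}\|=o(R)\ \text{ for }l\in C'\setminus\{k\}.
\]
Otherwise it is \emph{loud}. The normalised variables of a quiet pair have constant limits, because $z_j-z_C$ is a weighted mean of the $z_{jl}$ with weights $m_l$, and likewise for $w$.

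\subsection{The necessary condition}
Consider an admissible sequence with a loud pair or an active light body. The \emph{weight} of a pair is $m_jm_k$ if it is near and $m_jm_k/R_{jk}$ if it is far. Let $\eta$ be the largest of the weights of the loud pairs and, if the light body is active, of $\eps$. Thus $\eta\to0$. Put $\theta=\lim\eps/\eta\in[0,\infty]$.

Call a pair \emph{kept} if its weight divided by $\eta$ tends to infinity. Kept far pairs are quiet. If $\theta=\infty$, the light body is not active and all near pairs are kept. If $\theta<\infty$, no pair containing the light body is kept.

Let $U'$ be the potential of the far pairs that are not kept. Define $V$, $S_C$ and $Q_C$ as the limits of $\eta^{-1}$ times, respectively, $U'$, the sum in the first line of \eqref{LJ}, and the sum in its second line. These quotients are bounded on a disc by (A2), so the limits exist along a subsequence.

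A proper cluster containing the light body is \emph{exceptional} if $0<\theta<\infty$. All other clusters are \emph{ordinary}.

\begin{lemma}\label{necessary}
There are an exponential polynomial $P$ and holomorphic germs $u_C,\iota_C,e_C$ at $t=0$ such that
\begin{gather}
\sum_Cu_C+V=P,\label{N1}\\
\ddot\iota_C=2u_C+4e_C+2S_C,\qquad \dot e_C=Q_C.\label{N2}
\end{gather}
For an ordinary cluster, either $u_C=\iota_C=0$ or
\begin{equation}\label{N3}
u_C=-\tfrac12\omega_C^2\iota_C .
\end{equation}
For an exceptional cluster, along the limit motion of the light body,
\begin{equation}\label{N4}
\theta\Psi=u_C+\tfrac12\omega_C^2\iota_C\ \text{ (two or more primaries)},\qquad
\theta\Psi=\iota_C\ \text{ (one primary)}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the \emph{auxiliary motion} with the same initial data, in which only the kept pairs interact. The light body is removed from it if $\theta<\infty$. A superscript $0$ refers to this motion. Its normalised variables have the same limits as those of the true motion.

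Let $\Delta z_k,\Delta w_k$ be the differences between the two motions, and put
\[
\Xi=\max_k\ m_k\bigl(|\Delta z_k/\zeta_C|+|\zeta_C\Delta w_k|\bigr),\qquad k\in C,
\]
where $k$ runs over the bodies of the auxiliary motion. We estimate the contributions to $m_k\Delta\ddot z_k/\zeta_C$ and $m_k\zeta_C\Delta\ddot w_k$.
\begin{itemize}
\item A kept near pair contributes $O(\Xi)$, by the Lipschitz bound for the force.
\item For a kept far pair $(k,l)$ we have $m_km_l(|\Delta z_{kl}|+|\Delta w_{kl}|)=O(R\,\Xi)$. So the force changes by $O(\Xi/R^2)$, and the contribution is $O(\Xi/R)$.
\item A far pair that is not kept exerts a force $O(\eta/R)$ and contributes $O(\eta)$.
\item A near pair that is not kept contributes $O(\eps)=O(\eta)$.
\end{itemize}
Gronwall's inequality gives $\Xi=O(\eta)$ on a fixed disc, and the same bound holds for the velocities. Hence, along a subsequence,
\[
\frac{U_C-U_C^0}{\eta}\to u_C,\qquad \frac{I_C-I_C^0}{\eta}\to\iota_C,\qquad \frac{E_C-E_C^0}{\eta}\to e_C .
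\]
For a kept far pair, the potential and the terms in the sums of \eqref{LJ} differ between the two motions by $O(\eta/R)$. Subtracting the two versions of \eqref{LJ} therefore gives \eqref{N2}. It also follows that
\[
U=U^0+\eta\Bigl(\sum_C u_C+V\Bigr)+o(\eta).
\]
Since $U$ is constant, $(U^0(t)-U^0(0))/\eta$ converges.

We apply Lemma~\ref{noether} to the auxiliary motion. For its near pairs, multiply the normalised $z_{jk}$ and $w_{jk}$ by $e^{-i\omega_Ct}$ and $e^{i\omega_Ct}$. Take as variables the resulting $z_{jk},w_{jk}$ of the kept pairs, their derivatives, the normalised $1/r_{jk}$, the weights, and the coefficients \eqref{coef}. With the exponential factors included, each coefficient obeys an equation $\dot c=i\mu c$ with $\mu\in\{0,\pm\omega_C\}$. The system is polynomial, and $U^0$ is a polynomial in its variables.

All coefficients other than the masses tend to zero. For the lower left entry of \eqref{coef}, this holds because kept far pairs are quiet. The kept near pairs are steady in the limit, and the kept far pairs are constant. So the initial data tend to an equilibrium, and Lemma~\ref{noether} gives \eqref{N1}.

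Finally, suppose that $C$ has at least two bodies in the auxiliary motion. Their limit is steady. So the gradient of $U_C^0+\frac12\omega_C^2I_C^0$ with respect to the rotated position of body $k$ is $m_k\,o(1)$, on the segment joining the two configurations. Passing from the auxiliary to the true positions of these bodies thus changes this function by $o(\Xi)=o(\eta)$. If the light body belongs to $C$ and was removed, restoring it adds $\eps\Phi+o(\eps)$. This proves \eqref{N3} and the first part of \eqref{N4}.

If $C$ has at most one body in the auxiliary motion, then either it is a single body, or $U_C=O(\eps)$ and $I_C=\eps r^2+o(\eps)$. This gives the remaining cases.
\end{proof}

\section{Proof of the theorem}

\subsection{The restricted problem in complex time}
Let $H_\pm$ be a half-plane $\pm\im t>y_0$. Let $\mathcal F_\pm$ be the class of functions on $H_\pm$ that are the sum of an exponential polynomial and finitely many convergent series
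\[
\sum_{k\ge1}c_ke^{\pm ik\lambda t/2},\qquad\lambda>0 .
\]
This class is closed under differentiation and under solving linear equations with constant coefficients. The \emph{polynomial part} $[f]_\pm$ of $f\in\mathcal F_\pm$ consists of the terms of exponent $0$ in the exponential polynomial. It is well defined, because the series are almost periodic with mean zero on horizontal lines. It commutes with $d/dt$.

We shall use two elementary facts. An exponential polynomial that is bounded on a horizontal line is a trigonometric polynomial. An almost periodic function that tends to zero at infinity vanishes identically.

\begin{lemma}\label{restricted}
Take a germ of a complex solution of the restricted problem. If there are two or more primaries, assume that none is at the centre of mass.
\begin{itemize}
\item[(a)] If $\Psi$ continues analytically along a path, so does the solution, without collision.
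\item[(b)] If $\Psi$ extends to an entire function, the solution is steady.
\item[(c)] If $\Psi$ continues to a function in $\mathcal F_\pm$, then $[\Psi]_\pm$ is constant.
\end{itemize}
\end{lemma}

\begin{proof}[Proof for two or more primaries]
We may take $\omega=1$.

(a) Suppose that the solution continues along the path up to, but not including, some point. Near that point $\Phi,\dot\Phi,\ddot\Phi$ are bounded, and so is $\dot z\dot w$ by \eqref{rest}. If all $1/r_j$ are bounded, then \eqref{rest} is a linear equation with bounded coefficients, and the solution continues.

Otherwise $r_j\to0$ along a sequence of times. By symmetry we may assume that $w\to\bar a_j$ and that $z$ has a limit in $\C\cup\{\infty\}$. Another term of $\Phi$ must cancel $m_j/r_j$, so only two possibilities remain.
\begin{itemize}
\item $z\to a_k$ with $k\ne j$. Then $|z-a_k|\asymp|w-\bar a_j|=:s$. Hence $|\Phi_z|\asymp|\Phi_w|\asymp s^{-3/2}$, while $\Phi_{zz},\Phi_{ww}=O(s^{-5/2})$ and $\Phi_{zw}=O(s^{-3/2})$.
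\item $z\to\infty$. Then $m_j/r_j\sim-\bar a_jz/2$, so $|w-\bar a_j|\asymp|z|^{-3}$. Hence $\Phi_z\to3\bar a_j/4\neq0$ and $|\Phi_w|\asymp|z|^4$, while $\Phi_{zz}=O(z^{-1})$, $\Phi_{ww}=O(z^7)$ and $\Phi_{zw}=O(z^3)$.
\end{itemize}
In both cases, with $\Pi=|\Phi_z\Phi_w|$,
\[
\Pi\to\infty,\qquad \Phi_{zz}/\Phi_z^2\to0,\qquad \Phi_{ww}/\Phi_w^2\to0,\qquad \Phi_{zw}/\Pi\to0 .
\]
The numbers $\Phi_z\dot z$ and $\Phi_w\dot w$ have bounded sum and product $O(\Pi)$, so both are $O(\Pi^{1/2})$. Equation \eqref{rest} gives
\[
\ddot\Phi=4\Phi_z\Phi_w+\Phi_{zz}\dot z^2+2\Phi_{zw}\dot z\dot w+\Phi_{ww}\dot w^2-2i(\Phi_z\dot z-\Phi_w\dot w).
\]
Every term after the first is $o(\Pi)$. So $\ddot\Phi$ is unbounded, a contradiction.

(b) By (a), $z$ and $w$ are entire. They omit the values $a_1,a_2$ and $\bar a_1,\bar a_2$ respectively. By Picard's theorem they are constant.

(c) We first prove a claim. \emph{Any sequence of collision-free holomorphic solutions on a disc has a subsequence along which, locally uniformly, either $\Phi$ converges to a finite limit or $\dddot\Phi\to0$.}

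By Montel's theorem we may assume that $z$ and $w$ converge spherically. If a holomorphic function $f$ tends to $\infty$ locally uniformly, then $\log|f|$ is positive and harmonic on smaller discs. So
\begin{equation}\label{harnack}
\dot f/f=O(\log|f|),\qquad \ddot f/f=O(\log^2|f|).
\end{equation}

Suppose that the limit of $z$ is the constant $a_j$. Then \eqref{rest} gives
\[
\sum_km_k\frac{z-a_k}{r_k^3}\to a_j\ne0,\qquad
\Bigl|\frac{z-a_k}{r_k^3}\Bigr|=|z-a_k|^{-1/2}|w-\bar a_k|^{-3/2}.
\]
If $w$ has a finite limit, the $j$-th term is unbounded and must be cancelled. So $w\to\bar a_k$ for some $k\neq j$, and $|z-a_j|\asymp|w-\bar a_k|^3$. The equation for $w$ gives $|w-\bar a_k|\asymp|z-a_j|^3$ in the same way, which is impossible.

If instead $w\to\infty$, the terms with $k\ne j$ tend to zero. So $|z-a_j|\asymp|w|^{-3}$ and $|r_j|^{-3}\asymp|w|^3$. The equation for $w$ then gives $|\ddot w-2i\dot w|\asymp|w|^4$, contrary to \eqref{harnack}.

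By Hurwitz's theorem and symmetry, all $z-a_j$ and $w-\bar a_j$ are therefore locally bounded away from zero. If both limits are finite, $\Phi$ converges along a subsequence.

Otherwise $\Lambda=(1+|z|)(1+|w|)\to\infty$ and $|r_j|^2\asymp\Lambda$. The inertial coordinate $\tilde z=ze^{it}$ satisfies
\[
\dot{\tilde z}=O\bigl((1+|z|)\log\Lambda\bigr),\qquad \ddot{\tilde z}=O\bigl((1+|z|)\Lambda^{-3/2}\bigr),
\]
and similarly for $\tilde w=we^{-it}$. Hence
\[
\frac{d^3}{dt^3}(zw)=\frac{d}{dt}\bigl(\ddot{\tilde z}\tilde w+\tilde z\ddot{\tilde w}\bigr)+2\bigl(\ddot{\tilde z}\dot{\tilde w}+\dot{\tilde z}\ddot{\tilde w}\bigr)\to0 .
\]
Also $\sum m_j/r_j\to0$. The claim follows.

Now let $\Phi\in\mathcal F_\pm$. By (a), the solution is holomorphic on $H_\pm$. Apply the claim to its translates along a horizontal line in $H_\pm$. We find that $\dddot\Phi$ is bounded on this line, and tends to zero along any sequence on which $\Phi\to\infty$. Boundedness shows that on the line $\Phi$ is a polynomial of degree at most three plus an almost periodic function, and that $\dddot\Phi$ is almost periodic.

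If $[\Phi]_\pm$ were not constant, $\Phi$ would tend to infinity along the line. Then $\dddot\Phi$ would tend to zero, and so would vanish identically. Thus $\Phi$ would be entire, and hence constant by (b), a contradiction.
\end{proof}

\begin{proof}[Proof for one primary]
Let $m$ be its mass, let $h$ and $c$ be the Kepler energy and angular momentum, and put $u=1/r$. Then
\[
\ddot\Psi=4h+2mu,\qquad \Psi u^2=1,\qquad \dot u^2=u^4(2h+2mu-c^2u^2).
\]
The first two identities show that $u$ continues with $\Psi$ and stays finite and non-zero. The equations for $z,w$ are then linear, which gives (a).

Suppose that $u$ is not constant and that $|u(t_0)|$ is large. Integrate the third identity along the ray from $u(t_0)$ to $\infty$. This gives a short path from $t_0$ on which $u\to\infty$. Hence $u$ is bounded on any set at positive distance from the boundary of its domain. Liouville's theorem now gives (b).

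In (c), $\ddot\Psi$ is bounded on a horizontal line. So $\Psi$ is a polynomial plus an almost periodic function there, and $u$ is almost periodic. If $[\Psi]_\pm$ were not constant, $u$ would tend to zero and so vanish identically, which is impossible.
\end{proof}

\subsection{The necessary condition cannot be satisfied}

\begin{lemma}\label{limit}
An admissible sequence has no loud pair and no active light body.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{necessary} applies. We have
\[
V=\sum\eta_{jk}V_{jk},
\]
where the sum runs over the far pairs for which $\eta_{jk}=\lim m_jm_k/(\eta R_{jk})$ is finite and positive, and $V_{jk}=\lim R_{jk}/r_{jk}$. Call these the \emph{top pairs}. Only they contribute to $S_C$ and $Q_C$. For an ordinary cluster with $\iota_C\not\equiv0$, equations \eqref{N2} and \eqref{N3} give
\begin{equation}\label{osc}
\ddot\iota_C+\omega_C^2\iota_C=4e_C+2S_C,\qquad\dot e_C=Q_C .
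\end{equation}

\emph{Case 1: the ballistic case.} All clusters are ordinary. Also $S_C=Q_C=0$, because the clusters have size $o(R)$ and internal velocities $o(R)$. So all $u_C$ are entire, and $V$ is entire by \eqref{N1}.

Each loud top pair has $V_{jk}=((\alpha+\beta t)(\bar\alpha+\bar\beta t))^{-1/2}$ with $\beta\ne0$ and $V_{jk}(0)=1$. There is at least one such pair, and the other top pairs give constants. The sum over the loud top pairs is thus an entire function that tends to zero at infinity. But it is positive at $t=0$, a contradiction.

\emph{Case 2: no top pair is loud.} Then $\eta\asymp\eps$, the light body is active, and its cluster is exceptional. Here $V$ is constant and $S_C=Q_C=0$. Equation \eqref{osc} shows that the $u_C$ of the ordinary clusters are entire. Equations \eqref{N1}, \eqref{N2} and \eqref{N4} then show that $\Psi$ is entire. By Lemma~\ref{restricted}(b) the light body is steady, a contradiction.

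\emph{Case 3: the case is not ballistic and some top pair is loud.} We take $\sigma=1$ in (A3). For $\sigma=-1$ the two half-planes exchange roles.

A top pair can contain the light body only if $\theta=\infty$, and then the light body is not active. So for a body $j\in C$ of a top pair, the limits of $(z_j-z_C)/R$ and $(w_j-w_C)/R$ are either zero or multiples of $e^{i\omega_Ct}$ and $e^{-i\omega_Ct}$ respectively. By (A3), any non-zero limit is a multiple of $e^{-i|\omega_C|t}$, and the two clusters of a pair cannot contribute different frequencies. Hence, for each top pair,
\[
\frac{z_{jk}}R\to\alpha(1-\gamma\tau),\qquad \frac{w_{jk}}R\to\bar\alpha(1-\gamma'\tau),\qquad
V_{jk}=\bigl((1-\gamma\tau)(1-\gamma'\tau)\bigr)^{-1/2}.
\]
Here $\tau=e^{-i\lambda t}$, the numbers $\lambda>0$ and $\gamma,\gamma'=O(\delta)$ depend on the pair, and $V_{jk}\to1$ as $\tau\to0$. Call the pair \emph{moving} if $(\gamma,\gamma')\ne(0,0)$.

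There is a moving top pair. Indeed, take a loud top pair $(j,k)$. After exchanging $j$ and $k$ if necessary, there is a primary $l\ne j$ in the cluster $C$ of $j$, and $\|\zeta_C\|\asymp R$. One of $z_{jl}/R$ and $w_{jl}/R$ then has a non-constant limit. So at least one of $(j,k)$ and $(l,k)$ has non-constant normalised variables in the limit. That pair is loud, so its weight is $O(\eta)$. Its weight is also at least a constant times that of $(j,k)$. It is therefore a moving top pair.

Continue $V$, $S_C$ and $Q_C$ from a neighbourhood of $0$ down to a half-plane $H_-$. Continue them also up to a half-plane $H_+$, along a vertical line that avoids their singularities. Expanding in $\tau$ on $H_-$ and in $\tau^{-1/2}$ on $H_+$ shows that they belong to $\mathcal F_\pm$. A moving $V_{jk}$ tends to $1$ in $H_-$ and to $0$ in $H_+$. Therefore
\begin{equation}\label{jump}
[V]_--[V]_+=\sum_{\text{moving}}\eta_{jk}>0 .
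\end{equation}

The functions $S_C$ and $Q_C$ are linear combinations of the terms $\tau V_{jk}/(1-\gamma\tau)$ and $\tau V_{jk}/(1-\gamma'\tau)$. Such a term tends to zero in $H_-$. In $H_+$ it tends to zero, or equals $\tau$, or contains only odd powers of $\tau^{1/2}$. Hence $[S_C]_\pm=[Q_C]_\pm=0$, and $[e_C]_\pm$ is constant.

By \eqref{osc}, the $\iota_C$ and $u_C$ of the ordinary clusters continue to functions in $\mathcal F_\pm$. Their polynomial parts are constant, since $\omega_C\ne0$. If there is an exceptional cluster, its $u_C$, $\iota_C$ and $\Psi$ continue to $\mathcal F_\pm$ by \eqref{N1}, \eqref{N2} and \eqref{N4}. Lemma~\ref{restricted}(c) shows that $[\Psi]_\pm$ is constant. By \eqref{N2} and \eqref{N4}, so is $[\iota_C]_\pm$. Thus $[\ddot\iota_C]_\pm=0$ for every cluster.

Since $\dot Z,\dot W=o(R)$, we have $\dot V=\sum_CQ_C$, and so $\sum_C e_C=V+\text{const}$. Summing \eqref{N2} and using \eqref{N1} gives
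\[
\sum_C\ddot\iota_C=2P+2V+2\sum_CS_C+\text{const}.
\]
Take polynomial parts in the two half-planes. The exponential polynomial $P$ has the same polynomial part in both. Hence $[V]_+=[V]_-$, contrary to \eqref{jump}.
\end{proof}

\subsection{Proof of Proposition~\ref{inherit}}
By Lemma~\ref{base}, any sequence $x(\eps_n)$ is admissible. By Lemma~\ref{limit}, the ballistic case does not occur and the light body is not active. It follows from \eqref{scale} that there is a proper cluster. For each proper cluster, $\hat x_C(\eps)$ tends to a physical state $\hat p_C$ in which the primaries and the light body are steady, with angular velocity $\omega_C\ne0$.

\begin{lemma}\label{disc}
Fix $L>0$, and then a sufficiently small $\delta>0$. For small $\eps$, the solution starting at $x(\eps)$ is holomorphic on $|t|\le L\log(1/\eps)$. On this disc it satisfies
\begin{equation}\label{tube}
|\hat x_C(t)-\hat p_C|<\delta,\qquad \|\zeta_C(t)\|<\delta R_{CC'},\qquad |Z(t)-Z(0)|+|W(t)-W(0)|<\delta R_{CC'},
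\end{equation}
for all proper clusters $C$ in the first inequality, and all distinct clusters of a block in the other two.
\end{lemma}

\begin{proof}
The inequalities hold at $t=0$. As long as they hold, the far distances are $R(1+O(\delta))$ and the solution can be continued. Suppose that the lemma fails along a sequence $\eps_n$. Take the largest disc about $0$ on which the inequalities hold, and a boundary point $t_n$ at which one of them becomes an equality. We show that the states at $t_n$ form an admissible sequence.

The centres of the clusters have bounded accelerations, and their initial relative velocities are at most $\eps^aR$. Since $|t_n|\le L\log(1/\eps)$ and $R\ge\eps^{-a}$, the quantities $Z-Z(0)$, $W-W(0)$, $\dot Z$ and $\dot W$ are $o(R)$. This gives (A2) and the first condition of (A3). It also shows that the third inequality in \eqref{tube} stays strict.

By \eqref{LJ}, the internal energy of the primaries of a cluster changes at a rate $O(\eps+\eps^a)$. If a cluster consists of one primary and the light body, its Kepler energy changes at a rate $O(\eps^a)$. So these energies have the same limits at $t_n$ as at $0$.

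In the limit at $t_n$, the primaries form a split system with constant $U$, within distance $\delta$ of their limit at $t=0$. By goodness, each of its blocks is steady if $\delta$ is small. The central configurations are finite in number, and the energy fixes the size. So the primaries of $C$ have exactly the state they have in $\hat p_C$.

If the light body is in a proper cluster and is steady in the limit, it too has its state in $\hat p_C$. With two or more primaries, this follows from the nondegeneracy of its critical point of $\Phi$. With one primary, it follows from the Kepler energy. This gives (A1).

Finally $\dot\zeta_C/\zeta_C=i\omega_C+O(\delta)$ on the disc. So
\begin{equation}\label{zeta}
\log|\zeta_C(t_n)|=-\omega_C\im t_n+O\bigl(\delta L\log(1/\eps)\bigr).
\end{equation}
Suppose that $\|\zeta_C(t_n)\|\asymp R\ge\eps^{-a}$ and that $\delta L$ is small. Then $|\im t_n|$ is at least a fixed multiple of $\log(1/\eps)$, and $\log|\zeta_C|$ has the sign of $-\omega_C\im t_n$. If also $\|\zeta_{C'}(t_n)\|\asymp R$, then $|\omega_C|-|\omega_{C'}|=O(\delta L)$. There are only finitely many numbers $\omega_C$, so $|\omega_C|=|\omega_{C'}|$ for small $\delta$. Thus (A3) holds, with $\sigma$ the sign of $\im t_n$.

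If the second inequality in \eqref{tube} becomes an equality, then $C$ is proper and there is a loud pair. If the first does, the light body is active. Both contradict Lemma~\ref{limit}.
\end{proof}

Apply \eqref{zeta} at $t=iL\log(1/\eps)$, with $L>2b/|\omega_C|$ and $\delta$ small. It gives $\|\zeta_C\|>\eps^{-b}$. By \eqref{tube}, a proper cluster can then have no other cluster in its block. So some proper cluster is a whole block $B$. We finish by showing that $B$ is steady in $x(\eps)$.

The rotated state $y=\hat x_B$ obeys an autonomous equation $\dot y=X_\eps(y)$ on the slice $\zeta_B=1$. The field is holomorphic in $(y,\eps)$ near $(\hat p_B,0)$. It has the holomorphic first integral $h_\eps$, which is $E_B$ if $B$ has at least two primaries and the Kepler energy otherwise.

The equation $X_\eps=0$ says that the velocities are those of a rotation and that the positions solve the central configuration equation with the corresponding multiplier. At $\eps=0$ it splits into the equation for the primaries and the equilibrium equation for the light body. By $0$-regularity, the kernel of $DX_0(\hat p_B)$ is the tangent line to the curve of rescaled states. The differential of $h_0$ does not vanish on this line. So $(X_0,h_0)$ is an immersion at $\hat p_B$.

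By the implicit function theorem, the central configuration continues to small $\eps>0$. A complex rescaling of it gives a steady state $y_\eps\to\hat p_B$ with the same value of $h_\eps$ as $x(\eps)$. It depends semialgebraically on $\eps$. The immersion property gives a constant $A$ such that
\[
|y(t)-y_\eps|\le A|\dot y(t)|
\]
whenever $\eps$ is small and $y(t)$ lies in a fixed small neighbourhood of $\hat p_B$.

Put $M(s)=\max_{|t|\le s}|y(t)-y_\eps|$. Cauchy's estimate gives $M(s)\le e^{-1}M(s+eA)$ within the disc of Lemma~\ref{disc}. Iterating, we get $M(0)=O(\eps^{L/(eA)})$ for every $L$. Since $M(0)$ is a semialgebraic function of $\eps$, it vanishes for small $\eps$. Hence $B$ is steady in $x(\eps)$, contrary to the choice of $x(\eps)$. This proves Proposition~\ref{inherit}. \qed

\subsection{Proof of Theorem~\ref{main}}

\begin{lemma}\label{regular}
For each $k$, two masses are $k$-regular unless their ratio lies in a finite set. If $k\ge1$ and $(m_1,\dots,m_N)$ is $k$-regular, then $(m_1,\dots,m_N,\eps)$ is $(k-1)$-regular for all small $\eps$.
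\end{lemma}

\begin{proof}
For two bodies, the critical points of $\Phi$ are the five classical libration points \cite{Szebehely}. At the collinear ones the Hessian eigenvalues have opposite signs, so their ratio is not in $\mathcal B_k$. At the triangular ones the Hessian has trace $3$ and determinant $27m_1m_2/(4(m_1+m_2)^2)$. So only finitely many mass ratios give an eigenvalue ratio in $\mathcal B_k$. The centre of mass is critical only if $m_1=m_2$. This proves the first statement. It also handles the subsets made of one primary and the light body.

Now take at least two primaries together with the light body. Their central configurations have distances bounded below as $\eps\to0$. Otherwise rescale by the smallest distance, and keep the bodies at bounded rescaled distance from a closest pair. In the limit, \eqref{cc} says that these bodies all have the same acceleration under their mutual attraction. This is impossible both for two or more primaries and for one primary with the light body.

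Equation \eqref{cc} now bounds the configurations from above as well. Every limit consists of a central configuration of the primaries and a critical point $b_0$ of its $\Phi$. At $\eps=0$ the linearisation of \eqref{cc} is block triangular, and it is nondegenerate modulo rotation. The implicit function theorem gives property 1.

Let $b_\eps\to b_0$ be the position of the light body. The new amended potential is $\Phi^\eps(q)+\eps/|q-b_\eps|$, where $\Phi^\eps\to\Phi$ and $\nabla\Phi^\eps(b_\eps)=0$. Its critical points stay bounded and away from the primaries, and they accumulate only at critical points of $\Phi$. This gives property 2. At a limit point other than $b_0$, the Hessians converge to that of $\Phi$.

Consider critical points $b_\eps+v$ with $v\to0$, and let $H$ be the Hessian of $\Phi$ at $b_0$. Then
\[
Hv+o(|v|)=\eps v/|v|^3 .
\]
Along a subsequence, $v/|v|$ tends to an eigenvector of $H$, with eigenvalue $h_1=\lim\eps/|v|^3>0$. If $h_2$ is the other eigenvalue, the new Hessian tends to a matrix with eigenvalues $3h_1$ and $h_2-h_1$. Their ratio is $(h_2/h_1-1)/3$. It is not in $\mathcal B_{k-1}$, because $h_2/h_1\notin\mathcal B_k$. Since $\mathcal B_{k-1}$ is finite, property 3 follows.
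\end{proof}

Let $F_N$ be the finite set of ratios for which two masses are not $(N-2)$-regular, and fix $m_1,m_2$ with $m_2/m_1\notin F_N$. These two masses are good. Apply Proposition~\ref{inherit} and Lemma~\ref{regular} repeatedly. We find that $(m_1,\dots,m_N)$ is good if $m_3$ is small enough, then $m_4$ is small enough in terms of $m_3$, and so on. In particular every region \eqref{region} contains good masses.

The good values of $(m_3,\dots,m_N)$ form a semialgebraic set, described by the signs of finitely many polynomials. For large $\kappa$, each of these polynomials has constant sign on the region \eqref{region}. The reason is that one monomial dominates there: the one of lowest degree in $m_N$, then in $m_{N-1}$, and so on. Hence the whole region consists of good masses.

Finally, the semialgebraic set of all good masses has fibres of dimension $N-2$ over an open set of pairs $(m_1,m_2)$. It therefore has dimension $N$, and so has non-empty interior. Good masses satisfy Saari's conjecture, so Theorem~\ref{main} is proved. \qed

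\section{Summary and discussion}

We have proved Saari's conjecture in the plane for every number of bodies, on an open set of hierarchical masses.

The proof adds one light body at a time. A counterexample would give, in the limit, the necessary condition of Lemma~\ref{necessary}, which links the light body, the small oscillations of the clusters and the tides between them. We continued this condition to complex time. There the light body cannot collide with a primary while its amended potential stays regular, and Picard's theorem brings it to rest. The tidal potential has different mean values on the two sides of its complex singularities, and no oscillation can make up the difference. Positivity of the masses is essential in this last step, as the counterexamples of \cite{Roberts} would lead one to expect.

We close with two comments. First, Proposition~\ref{inherit} does not require the initial masses to be hierarchical. Any good and $0$-regular masses can be enlarged by a light body. So a proof of goodness for further masses with few bodies, together with $k$-regularity, would give new open sets with $k+1$ more bodies.

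Second, the method has clear limits. It gives no numerical value of $\kappa$. It is planar, because Lemma~\ref{restricted} uses the factorisation of $r_j^2$ into two linear factors. For comparable masses, several complex collisions can occur at once with comparable strengths, and we do not know how to exclude their cancellation. The conjecture for arbitrary masses remains open.

\begin{thebibliography}{99}
\bibitem{Saari} D.~G. Saari, On bounded solutions of the $n$-body problem, in \emph{Periodic Orbits, Stability and Resonances}, Reidel, Dordrecht, 1970, 76--81.
\bibitem{McCord} C. McCord, Saari's conjecture for the planar three-body problem with equal masses, \emph{Celest. Mech. Dyn. Astron.} 89 (2004) 99--118.
\bibitem{Moeckel1} R. Moeckel, A computer-assisted proof of Saari's conjecture for the planar three-body problem, \emph{Trans. Amer. Math. Soc.} 357 (2005) 3105--3117.
\bibitem{Moeckel2} R. Moeckel, A proof of Saari's conjecture for the three-body problem in $\mathbb R^d$, \emph{Discrete Contin. Dyn. Syst. Ser. S} 1 (2008) 631--646.
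\bibitem{MitraCao} A. Mitra and P.~M. Cao, Saari's conjecture for four equal masses in the plane, arXiv:2612.01111.
\bibitem{DPS} F. Diacu, E. P\'erez-Chavela and M. Santoprete, Saari's conjecture for the collinear $n$-body problem, \emph{Trans. Amer. Math. Soc.} 357 (2005) 4215--4223.
\bibitem{RM} G.~E. Roberts and L. Melanson, Saari's conjecture for the restricted three-body problem, \emph{Celest. Mech. Dyn. Astron.} 97 (2007) 211--223.
\bibitem{Zhou} Q. Zhou, Equilibrium finiteness and Saari's conjecture for the planar circular restricted $N$-body problem, arXiv:2611.33570.
\bibitem{YZ} X. Yu and S. Zhang, Saari's conjecture for elliptical motions and minimizing solutions of the $N$-body problem, \emph{SIAM J. Math. Anal.} 48 (2016) 709--724.
\bibitem{SS} T. Schmah and C. Stoica, Saari's conjecture is true for generic vector fields, arXiv:math/0510012.
\bibitem{Roberts} G.~E. Roberts, Some counterexamples to a generalized Saari's conjecture, \emph{Trans. Amer. Math. Soc.} 358 (2006) 251--265.
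\bibitem{claim} A proof of Saari's conjecture, preprint, arXiv:2212.09718.
\bibitem{FFOT} T. Fujiwara, H. Fukuda, H. Ozaki and T. Taniguchi, Saari's homographic conjecture for general masses in planar three-body problem under Newton potential and a strong force potential, arXiv:1503.00407.
\bibitem{AK} A. Albouy and V. Kaloshin, Finiteness of central configurations of five bodies in the plane, \emph{Ann. of Math.} 176 (2012) 535--588.
\bibitem{Xia} Z. Xia, Central configurations with many small masses, \emph{J. Differential Equations} 91 (1991) 168--179.
\bibitem{FY} J.-P. Fran\c{c}oise and Y. Yomdin, Bernstein inequalities and applications to analytic geometry and differential equations, \emph{J. Funct. Anal.} 146 (1997) 185--205.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, Berlin, 1998.
\bibitem{Szebehely} V. Szebehely, \emph{Theory of Orbits}, Academic Press, New York, 1967.
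\end{thebibliography}

\end{document}
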